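\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newenvironment{proof}{\vspace{6pt}\noindent{\em Proof}: }{{\hfill $\Box$}\vspace{6pt}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\Inf}{\mathsf{I}}
\newcommand{\KL}{\mathsf{D}}
\newcommand{\TC}{\mathsf{TC}}
\newcommand{\h}{\mathsf{h}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}

\title{Upper Bounds on Matching Families with Few Dot Products over Arbitrary Moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A matching family of size $k$ in $\Z_m^n$ whose dot products take $r$ values gives an $r$-query locally decodable code, called a \emph{matching vector code}, with message length $k$ and length $N=m^n$. We show that every such code satisfies $\log N\geq \frac12(\log k)^{1+c/\log r}$, where $c>0$ is an absolute constant and the modulus $m$ is arbitrary. Hence matching vector codes of polynomial length need $(\log k)^{\Omega(1)}$ queries. This is tight up to the exponent. We also show that $\log k\leq (2\log m)^{O(\log r)}\sqrt n$. Earlier subexponential bounds concerned a constant modulus or at most three values.
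\end{abstract}

\section{Introduction}
\label{sec:intro}

\IEEEPARstart{L}{\sc ocally Decodable Codes.} An $r$-query \emph{locally decodable code} (LDC) encodes $k$ symbols into $N$ symbols so that any one message symbol can be recovered, with good probability, from $r$ positions of a corrupted codeword \cite{KT00}. A basic question is how small $r$ can be when $N$ is polynomial in $k$. Reed--Muller codes achieve $r=(\log k)^{1+\epsilon}$. For constant $r$, the codes of Yekhanin \cite{Yek08} and Efremenko \cite{Efr12} are far shorter than Reed--Muller codes. It is therefore natural to ask whether their framework, with a well-chosen modulus, can reach polynomial length with $(\log k)^{o(1)}$ queries. We show that it cannot, when queries are counted as in the standard formulation below.

{\sc Matching Families.} The framework rests on the following object.

\begin{definition}
{\em (Matching Family)} Let $S\subseteq\Z_m\setminus\{0\}$. Vectors ${\bf u}_1,\ldots,{\bf u}_k,{\bf v}_1,\ldots,{\bf v}_k\in\Z_m^n$ form an \emph{$S$-matching family} of size $k$ if $\langle{\bf u}_i,{\bf v}_j\rangle$ is $0$ when $i=j$ and lies in $S$ otherwise. The family is \emph{$r$-restricted} if $|S|+1\leq r$.
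\end{definition}

Dvir, Gopalan and Yekhanin \cite{DGY11} turn an $r$-restricted family into an $r$-query LDC with message length $k$ and length $N=m^n$. We call this code an \emph{$r$-query matching vector (MV) code}. Lower bounds for MV codes are thus upper bounds for restricted matching families. To cover the whole framework, they must hold when $m$ and $r$ grow.

{\sc Bounds.} For a fixed $m$ with $t$ distinct prime factors, Grolmusz \cite{Gro00} constructed families of size $\exp(\Omega((\log n)^t/(\log\log n)^{t-1}))$. The known upper bounds are of two kinds.

Bounds of the first kind allow a large modulus and come from spectral or Fourier arguments. Dvir {\it et al.}~\cite{DGY11} proved $k=O(m^{n/2})$ for prime $m$. Chee, Ling, Wang and Zhang \cite{CLWZ13} proved $k=O(m^{0.625n+0.125})$ when $n$ is constant and $m$ is a product of two nearly equal primes, and they raised the question of general moduli. Bhowmick, Dvir and Lovett \cite{BDL14} obtained $N\geq k^{2-o(1)}$ for all $m$ when $r$ is small, and Dvir and Hu \cite{DH13} obtained $N\geq k^{19/18}$ without a condition on $r$. None of these bounds on $N$ is more than quadratic.

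Bounds of the second kind are subexponential in $n$. For constant $m$, it was shown in \cite{BDL14} that $\log k=O(n/\log n)$ under the polynomial Freiman--Ruzsa conjecture, which Gowers, Green, Manners and Tao have since proved \cite{GGMT25,GGMT24}. Doron and Goodman \cite{DG26} established approximate duality with polynomial bounds in groups of bounded torsion, and deduced a further improvement for constant $m$. Saraogi \cite{Sar26} proved $\log k=O(\sqrt{n\log n\log m})$ when $r=3$ and $m\leq\sqrt n$, and reports an independent proof by Aggarwal and Obremski.

{\sc Our Results.} All logarithms are binary. We show that there is an absolute constant $C$ such that, for all $m$, $n$ and $r$, every $r$-restricted family of size $k\geq2$ in $\Z_m^n$ satisfies
\begin{equation}
\label{eq:main1}
\log k\leq\left(\frac{2n\log m}{\log k}\right)^{C\log r}
\end{equation}
and
\begin{equation}
\label{eq:main2}
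\log k\leq(2\log m)^{C\log r}\sqrt n
\end{equation}
(see Theorem \ref{thm:main}). For MV codes this has the following consequences (see Corollary \ref{cor:codes}).
\begin{enumerate}
\item Over any modulus, polynomial length requires $(\log k)^{\Omega(1)}$ queries. As $(\log k)^{1+\epsilon}$ queries suffice, the optimal query complexity of polynomial-length MV codes is $(\log k)^{\Theta(1)}$.
\item Over any modulus, a constant number of queries requires $\log N\geq(\log k)^{1+\Omega(1)}$.
\item A constant number of queries requires $\log N\geq(\log k)^{2-o(1)}$ as long as $\log m\leq(\log k)^{o(1)}$.
\end{enumerate}
Our bounds do not reach Grolmusz's construction, and they say nothing about LDCs outside the framework.

{\sc Our Techniques.} We study the matrix of dot products and the group generated by its columns. We repeatedly pass to a large subfamily for which this group is much smaller. Each step has three parts.

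First, we produce many nearly independent random multiples of columns whose sum lies in a small set of large Fourier coefficients. If $m$ has only small prime factors, this follows from a residue missed modulo a small divisor of $m$. If $m$ has a large prime factor $p$, we choose the multipliers one at a time from subsets of $\Z_p$ of density at least $1/(2r)$.

Second, we deduce that a \emph{uniformly random} linear combination of many of these columns has less than full entropy (see Lemma \ref{lem:weights}). Even when $p$ is huge, a uniform coefficient can be assembled from three of our multipliers using integer weights of size $r^{O(1)}$. This is why the cost is governed by $r$ rather than by $p$.

Third, we show that this entropy deficit forces many columns into a coset of a subgroup of large index (see Theorem \ref{thm:coset}). Here we need a Freiman-type theorem whose constant is independent of the modulus, whereas the constant in \cite{GGMT24} grows polynomially with it. We include a proof of such a tool (see Theorem \ref{thm:freiman}), which uses Strassen's matrix multiplication algorithm \cite{Str69}.

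{\sc Related Work.} Turning a missing dot product into a bias, and then removing a factor of the modulus, is the strategy of \cite{BDL14}. It builds on the approximate duality of Ben-Sasson and Ron-Zewi \cite{BR15}. The principle that a set not concentrated on cosets must mix under addition is central to \cite{DG26}. Theorem \ref{thm:freiman} follows the entropic decrement scheme of \cite{GGMT25} with a different decrement step. We also use ideas from Tao's entropic sumset theory \cite{Tao10}, Bukh's binary expansion of dilates \cite{Buk08}, and correlation rounding by conditioning \cite{RT12}. Ball, Podolskii and Prior \cite{BPP26} recently constructed three-query LDCs shorter than Efremenko's. Their codes do not come from matching families.

{\sc Organization.} Section \ref{sec:forms} relates random linear forms to subgroups. Section \ref{sec:main} proves (\ref{eq:main1}) and (\ref{eq:main2}). Section \ref{sec:con} lists what remains open.

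\section{Random Linear Forms and Associated Subgroups}
\label{sec:forms}

In this section $d\geq2$ and $G$ is a finite $\Z_d$-module. Random variables take finitely many values. Throughout the paper, the constants $C_0,C_1,C_2$ and all implied constants are absolute.

We write $\Ent$, $\Inf$ and $\KL$ for entropy, mutual information and Kullback--Leibler divergence. The \emph{total correlation} of ${\bf W}=(W_1,\ldots,W_t)$ is $\TC({\bf W})=\sum_b\Ent(W_b)-\Ent({\bf W})$. It is at most the divergence of ${\bf W}$ from any product distribution, and at least the mutual information between any two disjoint groups of coordinates.

We use two standard inequalities for \emph{independent} $G$-valued variables (see \cite{Tao10,GGMT25}). The first is the Kaimanovich--Vershik inequality \cite{KV83}:
\begin{equation}
\label{eq:KV}
\Ent\Big(X+\sum_iY_i\Big)-\Ent(X)\leq\sum_i\big(\Ent(X+Y_i)-\Ent(X)\big).
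\end{equation}
The second is Ruzsa's triangle inequality:
\begin{equation}
\label{eq:Ruzsa}
\Ent(X-Y)+\Ent(Z)\leq\Ent(X-Z)+\Ent(Z-Y).
\end{equation}
For two distributions, sampled independently, put $\dist(X,Y)=\Ent(X-Y)-\frac12\Ent(X)-\frac12\Ent(Y)$. This quantity is nonnegative and, by (\ref{eq:Ruzsa}), satisfies the triangle inequality.

Let $X'$ be an independent copy of $X$. For $a\in\Z_d$, define
\begin{equation*}
\begin{split}
\Delta_a(X)&=\Ent(X+aX')-\Ent(X)\geq0,\\
\delta(X)&=\Delta_1(X)+\frac1d\sum_{a\in\Z_d}\Delta_a(X).
\end{split}
\end{equation*}

\begin{lemma}
\label{lem:absorb}
Let $X_1,\ldots,X_s$ be independent, and let ${\bf Z}=(Z_1,\ldots,Z_s)$ be any random vector independent of them. For all $a_1,\ldots,a_s\in\Z_d$,
\begin{equation*}
\begin{split}
&\Ent\Big(\sum_ia_i(X_i+Z_i)\Big)-\Ent\Big(\sum_ia_iX_i\Big)\\
&\qquad\leq\sum_i\big(\Ent(X_i+Z_i)-\Ent(X_i)\big).
\end{split}
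\end{equation*}
\end{lemma}

\begin{proof}
The left side is the mutual information between ${\bf Z}$ and $\sum_ia_i(X_i+Z_i)$. This is at most $\Inf({\bf Z};(X_i+Z_i)_i)$, which is at most the right side by subadditivity.
\end{proof}

\begin{lemma}
\label{lem:dilates}
For every $X$, we have $\Delta_{-1}\leq2\Delta_1$, $\Delta_{-2}\leq5\Delta_1$, and $\Delta_a\leq2\delta$ for all $a\in\Z_d$.
\end{lemma}

\begin{proof}
Apply (\ref{eq:Ruzsa}) with $Y$ a copy of $X$ and $Z$ a copy of $-X$ to get the first bound. Lemma \ref{lem:absorb}, applied to two copies of $X$ and ${\bf Z}=(aX',bX')$, gives $\Delta_{a+b}\leq\Delta_1+\Delta_a+\Delta_b$. This implies the second bound. For the third, average $\Delta_a\leq\Delta_1+\Delta_b+\Delta_{a-b}$ over $b$.
\end{proof}

A \emph{linear circuit} has input wires and gates. Each gate creates a new wire with value $ax+by$, where $x$ and $y$ are the values on two distinct earlier wires and $a,b\in\Z_d$ (possibly $b=0$).

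\begin{lemma}
\label{lem:circuit}
{\em (Circuit Lemma)} Feed independent copies of $X$ to a linear circuit. The values on any $j$ wires have joint entropy at most
$$j\,\Ent(X)+\sum_{\rm gates}\big(\Delta_{-a}(X)+\Delta_{-b}(X)\big).$$
\end{lemma}

\begin{proof}
Let ${\bf X}$ be the vector of inputs and let $s$ be the number of gates. Attach to every wire $z$ a variable $X_z$: the input itself if $z$ is an input wire, and a fresh independent copy of $X$ otherwise. For a gate $z=ax+by$, put $E_z=X_z-aX_x-bX_y$, and let ${\bf E}=(E_z)_z$.

By induction, the value on a wire $z$ equals $X_z$ plus a fixed linear function of ${\bf E}$. So the $j$ values have entropy at most $j\,\Ent(X)$ given ${\bf E}$. They are functions of ${\bf X}$, so removing the conditioning adds at most $\Inf({\bf X};{\bf E})$. Given ${\bf X}$, the vector ${\bf E}$ and the $s$ fresh copies determine each other. Hence
$$\Inf({\bf X};{\bf E})=\Ent({\bf E})-s\,\Ent(X)\leq\sum_z\big(\Ent(E_z)-\Ent(X)\big),$$
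and (\ref{eq:KV}) bounds each term.
\end{proof}

The next lemma is a form of the entropic Balog--Szemer\'edi--Gowers lemma \cite{Tao10}. In it and in Lemma \ref{lem:fibre}, the variables $P$ and $Q$ may be dependent.

\begin{lemma}
\label{lem:bsg}
Let $X$ be the conditional distribution of $P$ given $Q$. Then
$$\E\,\Delta_1(X)\leq3\,\Inf(P;Q)+2\Ent(P+Q)-\Ent(P)-\Ent(Q).$$
\end{lemma}

\begin{proof}
Let $P_1,P_2$ be conditionally independent copies of $P$ given $Q$. Each of the pairs $(P_1,P_2+Q)$ and $(P_2,P_1+Q)$ determines $P_1+P_2+Q$, and together they determine $(P_1,P_2,Q)$. Submodularity gives
\begin{equation*}
\begin{split}
&\Ent(P_1+P_2+Q)+\Ent(Q)+2\Ent(P|Q)\\
&\qquad\leq2\Ent(P)+2\Ent(P+Q).
\end{split}
\end{equation*}
Now use $\Ent(P_1+P_2|Q)\leq\Ent(P_1+P_2+Q)$.
\end{proof}

\begin{lemma}
\label{lem:fibre}
Suppose that $\Ent(Q|\Omega)=\Ent(P+aQ|\Omega)=e$ for every $a\in\Z_d$, and let $\eta=\Inf(P;Q|\Omega)$. Let $X$ be the conditional distribution of $P$ given $(Q,\Omega)$. Then $\E\,\delta(X)\leq32\eta$.
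\end{lemma}

\begin{proof}
Everything below is conditioned on $\Omega$, which we suppress. Given $(P,Q)$, independently sample $Q^*$ from the distribution of $Q$ given $P$, and $P^*$ from the distribution of $P$ given $Q$. Then $Z=(Q^*,P^*)$ satisfies $\Inf(Z;P,Q)\leq2\eta$.

Since $(P,Q^*)$ is distributed as $(P,Q)$, we may take $X$ to be the distribution of $P$ given $Q^*$. Let $Y$ be the distribution of $Q$ given $P^*$. Both have expected entropy $e-\eta$. Given $Z$, sample $P^\circ$ from $X$ and $Q^\circ$ from $Y$, independently of each other and of $(P,Q)$. Lemma \ref{lem:bsg} gives
$$\Ent(P^\circ+P|Z)\leq\Ent(P^\circ+P|Q^*)\leq e+2\eta,$$
and the same bound holds for $Q^\circ+Q$.

Fix $a$ and put $T=P+aQ$. Given $T$, the pair $(P^\circ+P,Q^\circ+Q)$ determines $P^\circ+aQ^\circ$. Given $(P^\circ,Q^\circ)$ as well, it determines $(P,Q)$. Therefore
\begin{equation*}
\begin{split}
2e+4\eta&\geq\Ent(P^\circ+P,Q^\circ+Q\,|\,Z,T)\\
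&\geq\Ent(P^\circ+aQ^\circ|Z)+\Ent(P,Q|Z,T).
\end{split}
\end{equation*}
The last term is at least $(2e-3\eta)-e$. So, for independent samples of $X$ and $Y$, we have $\E\,\Ent(X+aY)\leq e+7\eta$ for every $a$.

Finally, (\ref{eq:Ruzsa}) and data processing give
\begin{equation*}
\begin{split}
\Ent(X+aX')&\leq\Ent(X+aY)+\Inf(X';a(X'-Y))\\
&\leq\Ent(X+aY)+\Ent(X-Y)-\Ent(Y).
\end{split}
\end{equation*}
Thus $\E\,\Delta_a(X)\leq16\eta$ for every $a$.
\end{proof}

\begin{theorem}
\label{thm:freiman}
For every distribution $X$ on $G$, there is a subgroup $F\leq G$ such that $\log|F|\leq\Ent(X)+C_0\delta(X)$ and $\Ent(X\bmod F)\leq C_0\delta(X)$.
\end{theorem}

\begin{proof}
Write $\delta=\delta(X)$. We first find a distribution $\tilde X$ with
\begin{equation}
\label{eq:decrement}
\delta(\tilde X)\leq\delta/2\quad{\rm and}\quad\dist(X,\tilde X)=O(\delta).
\end{equation}
Let $w$ be a power of two, to be fixed below. Let $A$ be uniform in ${\rm GL}_{4w}(\Z_d)$, and let $(Z_1,\ldots,Z_{4w})$ be the image under $A$ of $4w$ independent copies of $X$. Put $e_j=\Ent(Z_j|A,Z_{<j})$. Then $\sum_je_j=4w\,\Ent(X)$. The distribution of $A$ is invariant under row operations. So, for $j<4w$, the hypothesis of Lemma \ref{lem:fibre} holds with
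$$\Omega=(A,Z_{<j}),\quad Q=Z_j,\quad P=Z_{j+1},$$
and with $e=e_j$ and $\eta=e_j-e_{j+1}\geq0$.

For each fixed $A$, Strassen's algorithm \cite{Str69} is a linear circuit with $O(w^{\log7})$ gates that multiplies $A$ by a $4w\times4w$ input matrix. Fill the input with independent copies of $X$, and apply Lemmas \ref{lem:circuit} and \ref{lem:dilates} to the first $i$ rows of the output. The output columns are independent and identically distributed. Dividing by their number, we get
$$e_1+\cdots+e_i\leq i\,\Ent(X)+K\delta,\qquad K=O(w^{\log7-1}).$$
Taking $i=w$ gives $e_w\leq\Ent(X)+K\delta/w$. Taking $i=2w$ and subtracting from the full sum gives $e_{2w}\geq\Ent(X)-K\delta/w$. Hence $e_j-e_{j+1}\leq2K\delta/w^2$ for some $w\leq j<2w$. Since $\log7<3$, we can fix $w$ to be an absolute constant with $2K/w^2\leq1/256$.

Let $\tilde X$ be the distribution of $Z_{j+1}$ given $(A,Z_{\leq j})$. Lemma \ref{lem:fibre} gives $\E\,\delta(\tilde X)\leq\delta/8$. We also have $\E\,\Ent(\tilde X)=e_{j+1}\geq\Ent(X)-O(\delta)$. By (\ref{eq:KV}) and Lemma \ref{lem:dilates},
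$$\E\,\Ent(X-\tilde X)\leq\Ent(X-Z_{j+1}|A)\leq\Ent(X)+8w\delta.$$
So $\E\,\dist(X,\tilde X)=O(\delta)$. By Markov's inequality, some outcome satisfies (\ref{eq:decrement}).

Iterate (\ref{eq:decrement}) and take a limit point $X_\infty$ of the resulting distributions. Then $\dist(X,X_\infty)=O(\delta)$ and $\Delta_1(X_\infty)=0$. The latter says that $X_\infty$ is invariant under translation by differences of points in its support. So it is uniform on a coset of a subgroup $F$, and
$$\dist(X,X_\infty)=\Ent(X\bmod F)+\tfrac12\big(\log|F|-\Ent(X)\big).$$
As $\Ent(X)\leq\log|F|+\Ent(X\bmod F)$, both claims follow.
\end{proof}

For a random vector ${\bf V}\in G^t$, define
$$\h({\bf V})=\Ent\big(\langle\alpha,{\bf V}\rangle\,\big|\,\alpha\big),$$
where $\alpha\in\Z_d^t$ is uniform and independent of ${\bf V}$. The coordinates of ${\bf V}$ may be dependent.

\begin{theorem}
\label{thm:coset}
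Let $|G|=2^L$, let $\nu$ be a distribution on $G$, and let $g>0$. Suppose that ${\bf V}\in G^t$ satisfies $\KL({\bf V}\|\nu^{t})\leq L$ and $\h({\bf V})\leq L-g$. Then some subgroup of index at least $2^{g/4}$ has a coset of $\nu$-measure at least $2^{-\lambda}$, where $\lambda=O((L/g)^2L/t)$.
\end{theorem}

\begin{proof}
We describe a step that applies to any random vector ${\bf V}$ over any finite $\Z_d$-module. Let $h=\h({\bf V})$ and let $q$ be a positive integer. Take independent uniform $\alpha_1,\alpha_2,\ldots\in\Z_d^t$, and put $Z_j=\langle\alpha_j,{\bf V}\rangle$ and $e_j=\Ent(Z_j|\alpha_{\leq j},Z_{<j})$. Then $h=e_1\geq e_2\geq\cdots\geq0$, so $e_j-e_{j+2}\leq2h/q$ for some $j\leq q$.

Let $\Sigma=(\alpha_{\leq j+1},Z_{\leq j})$, and let $X$ be the distribution of $Z_{j+1}$ given $\Sigma$. Each $\alpha_{j+1}+a\alpha_j$ is uniform, so Lemma \ref{lem:fibre} applies with $\Omega=(\alpha_{\leq j+1},Z_{<j})$. It gives $\E\,\delta(X)\leq64h/q$. Let $F=F(\Sigma)$ be the subgroup given by Theorem \ref{thm:freiman}, and let $\pi$ denote reduction modulo $F$.

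For any $P,P'$ and any fixed subgroup,
\begin{equation*}
\begin{split}
\Ent(P+P')&\geq\Ent(\pi(P+P'))+\Ent(P\,|\,\pi P,P')\\
&\geq\Ent(\pi P')-2\Ent(\pi P)+\Ent(P|P').
\end{split}
\end{equation*}
Apply this to $P=Z_{j+1}$ and $P'=Z_{j+2}$, conditioned on $(\Sigma,\alpha_{j+2})$. On average, the left side is $e_{j+1}$, the last term is $e_{j+2}$, and $\Ent(\pi P)=O(h/q)$. With $\beta=C_1/q$, we conclude that
\begin{equation*}
\begin{split}
&\Inf(\Sigma;{\bf V})\leq qh,\qquad\E\log|F|\leq(1+\beta)h,\\
&\E\,\h(\pi{\bf V}\,|\,\Sigma)\leq\beta h,
\end{split}
\end{equation*}
where $\h(\cdot\,|\,\Sigma)$ is $\h$ of the conditional distribution.

Now take $q=\lceil8C_1L/g\rceil$, so that $\beta\leq g/(8L)\leq1/8$. Apply the step again to the conditional distribution of $\pi{\bf V}$ over $G/F$, and continue. Let $\Sigma$ now denote everything revealed, and let $F\leq G$ be the kernel of the composed reductions. Summing geometric series, after enough steps we have
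\begin{equation*}
\begin{split}
&\Inf(\Sigma;{\bf V})\leq2qL,\qquad\E\,\h(\pi{\bf V}\,|\,\Sigma)\leq L/t,\\
&\E\log|F|\leq(1+4\beta)(L-g)\leq L-g/2.
\end{split}
\end{equation*}

Each coordinate $V_b$ is a difference of two uniformly distributed linear forms in ${\bf V}$. Hence $\Ent(\pi V_b|\Sigma)\leq2L/t$. The expected divergence from $\nu^t$ of the distribution of ${\bf V}$ given $\Sigma$ is at most $L+2qL$. Divergence from a product is superadditive over the coordinates and does not increase under $\pi$. So, for a uniform $b\in[t]$,
$$\E\big[-\log\nu(V_b+F)\big]\leq(2q+3)L/t.$$
The event $L-\log|F|\geq g/4$ has probability at least $g/(4L)$. Some outcome in this event therefore has $-\log\nu(V_b+F)\leq(4L/g)(2q+3)L/t$.
\end{proof}

\section{Main Result}
\label{sec:main}

Fix $r\geq2$ and put
$$\rho=2^{15}r^6,\qquad J=\lceil\log(r\rho)\rceil,\qquad R=2^J.$$
Note that $J=O(\log r)$.

\subsection{From One Sum to Weighted Sums}

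If a sum of nearly independent variables has an entropy deficit, then on some long interval the deficit survives all small integer weights.

\begin{lemma}
\label{lem:weights}
Let $G$ be a $\Z_d$-module of size $2^L$, let $t$ be a power of two, and let ${\bf W}\in G^t$ satisfy $\TC({\bf W})\leq\kappa$ and $\Ent(\sum_bW_b)\leq L-g$. Suppose that
$$g\geq1000J(\kappa+t)\quad{\rm and}\quad t\geq2(L/g)^{400J}.$$
Then there are intervals $\cA,\cB\subseteq[t]$, with $\cA$ to the left of $\cB$ and $|\cB|\geq\frac t2(g/L)^{400J}$, such that $Q=\sum_{b\in\cA}W_b$ has the following property.

Let ${\bf W}^{1},\ldots,{\bf W}^{6}\in G^{\cB}$ be random vectors such that each $(Q,{\bf W}^i)$ is distributed as $(Q,{\bf W}_{\cB})$. Let $c^i_b$ be random integers in $[0,R)$. Then, whatever the joint distribution,
$$\Ent\Big(\sum_{i=1}^6\sum_{b\in\cB}c^i_bW^i_b\,\Big|\,Q\Big)\leq L-0.6g.$$
\end{lemma}

\begin{proof}
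Let $\epsilon=1/(400J)$. Define the \emph{deficit} of a dyadic interval to be $L$ minus the entropy of the sum of the $W_b$ over it. Start from $[t]$. Whenever a half of the current interval has at least $1+\epsilon$ times its deficit, move to that half. There are at most $\epsilon^{-1}\log(L/g)$ moves, so we stop at an interval of length at least $t(g/L)^{400J}\geq2$.

Let $g'\geq g$ be its deficit, let $\cA$ and $\cB$ be its halves, and let $P=\sum_{b\in\cB}W_b$. Then $\Ent(P+Q)=L-g'$, and both $\Ent(P)$ and $\Ent(Q)$ exceed $L-g'-\epsilon g'$. Let $X$ be the distribution of $P$ given $Q$. We have $\E\,\Ent(X)\leq L-g'$, and Lemma \ref{lem:bsg} gives
$$\E\,\Delta_1(X)\leq D:=3\kappa+2\epsilon g'.$$

Expanding the weights in binary, write the sum in the statement as $Y=\sum_{i\leq6}\sum_{0\leq j<J}2^jY_{ij}$. Here each $Y_{ij}$ is the sum of the coordinates of ${\bf W}^i$ over a random subset $B=B_{ij}$ of $\cB$. Given $Q$, let the $X_{ij}$ be samples of $X$, independent of each other and of everything else.

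Since $\Ent(B)\leq t$, the expected total correlation of ${\bf W}^i$ given $(Q,B)$ is at most
$$\sum_{b\in\cB}\Ent(W_b)-\Ent({\bf W}_{\cB}|Q)+t\leq\kappa+t.$$
Conditioning first on $B$ and then on the coordinates outside $B$, we obtain
\begin{equation*}
\begin{split}
&\Ent(X_{ij}+Y_{ij}|Q)\\
&\quad\leq\Ent(X_{ij}+Y_{ij}\,|\,Q,B,{\bf W}^i_{\cB\setminus B})+\kappa+2t\\
&\quad\leq\Ent\Big(X_{ij}+\sum_{b\in\cB}W_b^i\,\Big|\,Q\Big)+\kappa+2t\\
&\quad\leq\E\,\Ent(X)+D+\kappa+2t.
\end{split}
\end{equation*}

Horner's rule computes $\sum2^jX_{ij}$ with fewer than $6J$ gates of the form $x+y$ or $2x+y$. By Lemmas \ref{lem:circuit} and \ref{lem:dilates}, its entropy given $Q$ is at most $L-g'+42JD$. Adding this conditionally independent sum to $Y$ does not decrease entropy, so Lemma \ref{lem:absorb} gives
\begin{equation*}
\begin{split}
\Ent(Y|Q)&\leq L-g'+42JD+6J(D+\kappa+2t)\\
&\leq L-0.76g'+150J(\kappa+t),
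\end{split}
\end{equation*}
which is at most $L-0.6g$.
\end{proof}

\subsection{A Compression Property}

Let $M$ be a matrix over $\Z_d$ with rows and columns indexed by a set $I$. By the Smith normal form, the groups generated by its rows and by its columns have the same size. We denote the logarithm of this size by $L(M)$. Let $\omega=\exp(2\pi\sqrt{-1}/d)$.

\begin{definition}
\label{def:adm}
{\em (Admissible Matrix)} The matrix $M$ is \emph{admissible} if
\begin{enumerate}
\item[(a)] $d$ is a prime, $d\geq\rho$, and $M$ has at most $r$ distinct entries; or
\item[(b)] $d\leq R$ and $|\E_{i,j\in I}\,\omega^{M_{ij}}|\geq1/(2R)$.
\end{enumerate}
\end{definition}

The next lemma produces uniform coefficients in case (a).

\begin{lemma}
\label{lem:three}
Let $p\geq\rho$ be a prime. Let $\theta_1,\theta_2,\theta_3$ be independent, each uniform on a subset of $\Z_p$ of density at least $1/(2r)$. There is an integer $1\leq c<R$ such that $\theta_1+c\theta_2+\theta_3$ takes every value with probability at least $1/(2p)$.
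\end{lemma}

\begin{proof}
Let $f_i(\xi)=\E\,\omega^{\xi\theta_i}$, with $d=p$. Parseval's identity gives $\sum_\xi|f_i(\xi)|^2\leq2r$. So the set $\Lambda_i$ of nonzero $\xi$ with $|f_i(\xi)|>1/(8r)$ has at most $128r^3$ elements. Choose $1\leq c\leq2^{14}r^6+1$ outside $\Lambda_2\Lambda_1^{-1}$. For every $\xi\neq0$, one of $|f_1(\xi)|$ and $|f_2(c\xi)|$ is at most $1/(8r)$. By the Cauchy--Schwarz inequality,
$$\sum_{\xi\neq0}|f_1(\xi)f_2(c\xi)f_3(\xi)|\leq\frac1{8r}(2r+2r)=\frac12.$$
Fourier inversion finishes the proof.
\end{proof}

\begin{theorem}
\label{thm:compress}
{\em (Compression Property)} Let $M$ be admissible, let $L=L(M)$, and let $G$ be the group generated by its columns. Let $s,t$ be positive integers and let $g\geq C_2J^2st$, where $C_2=6000$. Suppose that the sum of $s$ independent uniformly chosen rows takes each value with probability at most $2^{-2g}$. Then some coset of a subgroup of $G$ of index at least $2^{g/8}$ contains at least a $2^{-\lambda}$ fraction of the columns, where
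$$\lambda=(2L/g)^{O(J)}\cdot L/t.$$
\end{theorem}

\begin{proof}
The hypothesis implies $g\leq L/2$. Rounding down, we may assume that $t$ is a power of two. We may also assume that $t\geq2(L/g)^{400J}$, since otherwise we can take $\lambda=L$ and the zero subgroup. Let $\nu$ be the distribution of a uniformly chosen column, and let $\kappa=5Jt$.

For $x\in G$, put $f(x)=\E_{i\in I}\,\omega^{x(i)}$. By orthogonality, $\E_{x\in G}|f(x)|^{2s}$ is the probability that two independent sums of $s$ rows coincide, which is at most $2^{-2g}$. So the set
$$T=\{x\in G:|f(x)|\geq2^{-\kappa}\}$$
has at most $2^{L-2g+2s\kappa}\leq2^{L-g}$ elements.

We will find an interval $\cB$ with $|\cB|\geq\frac t2(g/L)^{400J}$ and a random vector ${\bf V}_{\cB}\in G^{\cB}$ such that
\begin{equation}
\label{eq:goal}
\KL({\bf V}_{\cB}\|\nu^{\cB})\leq L\quad{\rm and}\quad\h({\bf V}_{\cB})\leq L-g/2.
\end{equation}
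Theorem \ref{thm:coset} then gives the conclusion. Note that $g\geq1000J(\kappa+t)$, as Lemma \ref{lem:weights} requires.

\emph{Case (a).} For $x\in G$ and a column $v$, let
$$\Gamma(x,v)=\{\theta\in\Z_d:|f(x+\theta v)|^2\geq|f(x)|^2/(2r)\}.$$
The function $\theta\mapsto f(x+\theta v)$ is a linear combination of at most $r$ characters. If its mean square is $\sigma$, then its squared modulus never exceeds $r\sigma$. The squared modulus is therefore at least $\sigma/2\geq|f(x)|^2/(2r)$ on a set of density at least $1/(2r)$. So $\Gamma(x,v)$ has density at least $1/(2r)$.

Sample $V_1,\ldots,V_t$ independently from $\nu$. For $b=1,\ldots,t$ in turn, choose $\theta_b$ uniformly from $\Gamma(W_1+\cdots+W_{b-1},V_b)$ and set $W_b=\theta_bV_b$. As $f(0)=1$, the sum of the $W_b$ always lies in $T$. The pairs $(V_b,\theta_b)$ have joint density at most $(2r)^t$ with respect to a product distribution, so $\TC({\bf W})\leq\kappa$. Let $\cA$, $\cB$ and $Q$ be given by Lemma \ref{lem:weights}.

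Run this process up to the start of $\cB$. From there, run six coupled continuations ${\bf W}^1,\ldots,{\bf W}^6$, grouped into two triples, all using the same columns ${\bf V}_{\cB}$. The coupling at step $b$ is as follows.

For each triple, let $\mu$ be the product of the uniform distributions on its three current sets $\Gamma$, and take $c$ from Lemma \ref{lem:three}. Let $\mu_1$ be obtained by choosing a uniform element of $\Z_d$ and conditioning $\mu$ on $\theta_1+c\theta_2+\theta_3$ being that element. Then $\mu_1\leq2\mu$, so $\mu_0=2\mu-\mu_1$ is also a distribution. A fresh fair coin selects one of the two triples. The selected triple draws its multipliers from its $\mu_1$ and receives the weights $(1,c,1)$. The other draws from its $\mu_0$ and receives the weights $(0,0,0)$.

Averaged over the coin, each triple draws from its $\mu$. Hence each $(Q,{\bf W}^i)$ is distributed as $(Q,{\bf W}_{\cB})$. The weighted sum at step $b$ is $\alpha_bV_b$, where $\alpha_b$ is uniform given ${\bf V}$ and all earlier choices. So $\alpha\in\Z_d^{\cB}$ is uniform, and $\alpha$, ${\bf V}_{\cB}$ and $Q$ are independent. Lemma \ref{lem:weights} gives $\h({\bf V}_{\cB})\leq L-0.6g$. As ${\bf V}_{\cB}$ has distribution $\nu^{\cB}$, this proves (\ref{eq:goal}).

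\emph{Case (b).} For independent samples $V_b,V_b'$ of $\nu$, convexity gives
$$\E\,f\Big(\sum_{b=1}^t(V_b-V'_b)\Big)=\E_i\big|\E_j\,\omega^{M_{ij}}\big|^{2t}\geq(2R)^{-2t}.$$
The right side is at least $2\cdot2^{-\kappa}$, so the argument of $f$ lies in $T$ with probability at least $2^{-\kappa}$. Fixing the $V'_b$, we find a translate of $T$ that contains $\sum_bV_b$ with probability at least $2^{-\kappa}$.

Condition ${\bf V}$ on this event. Then $\TC({\bf V})\leq\KL({\bf V}\|\nu^t)\leq\kappa\leq L$ and $\Ent(\sum_bV_b)\leq L-g$. Apply Lemma \ref{lem:weights} to ${\bf W}={\bf V}$, with every ${\bf W}^i$ equal to ${\bf V}_{\cB}$. Take the weights $c_b^1$ to be independent and uniform in $[0,d)\subseteq[0,R)$, and the other weights to be zero. We get
$$\h({\bf V}_{\cB})\leq L-0.6g+\Inf({\bf V}_{\cB};Q)\leq L-0.6g+\kappa,$$
which again proves (\ref{eq:goal}).
\end{proof}

\subsection{On the Largest Restricted Matching Family in $\Z_m^n$}

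A \emph{matching matrix} is a square matrix over $\Z_m$ with at most $r$ distinct entries, whose zero entries are exactly the diagonal ones. For $I'\subseteq I$, the principal submatrix $M[I']$ is again a matching matrix, and $L(M[I'])\leq L(M)$. We call $M$ \emph{reduced} if its entries generate $\Z_m$. Any matching matrix can be made reduced, without changing $L(M)$, by replacing $\Z_m$ with the cyclic group that its entries generate. Homomorphisms are applied to matrices entrywise.

\begin{lemma}
\label{lem:maps}
Let $M$ be a matching matrix over $\Z_m$, where $m\geq2$. There are a divisor $d\geq2$ of $m$ and a set $\Phi$ of at most $R$ nonzero group homomorphisms $\Z_m\rightarrow\Z_d$ with the following property. Whenever $|I'|\geq2R$, the matrix $\phi(M[I'])$ is admissible for some $\phi\in\Phi$.
\end{lemma}

\begin{proof}
If $m$ has a prime factor $d\geq\rho$, use reduction modulo $d$. Otherwise, let $d=m$ if $m\leq r$, and let $d$ be the least divisor of $m$ greater than $r$ if $m>r$. Then $d\leq r\rho\leq R$, and some residue modulo $d$ does not occur off the diagonal. In $M[I']$, this residue has frequency at most $1/|I'|\leq1/(2d)$. By Fourier inversion,
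$$\sum_{\xi\neq0}\big|\E_{i,j\in I'}\,\omega^{\xi M_{ij}}\big|\geq1/2.$$
So we can take $\Phi$ to consist of the maps $x\mapsto\xi x\bmod d$ with $\xi\in\Z_d\setminus\{0\}$.
\end{proof}

\begin{lemma}
\label{lem:restrict}
Let $M$ be a square matrix over $\Z_m$, let $\phi:\Z_m\rightarrow\Z_d$ be a nonzero homomorphism, and let $L'=L(\phi(M))$.
\begin{enumerate}
\item Suppose that the columns of $\phi(M)$ indexed by $I'$ lie in a coset of a subgroup of index $2^x$ in the column group. Then $L(M[I'])\leq L(M)-x+\log d$. The same holds for rows.
\item If $\phi(M)$ is admissible, it has at most $2^{JL'/\log d}$ distinct rows.
\item Suppose that $M$ is a reduced matching matrix and that all rows of $\phi(M[I'])$ are equal. Then $M[I']$ has fewer distinct entries than $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
1) The coset generates a subgroup of index at least $2^x/d$. Its preimage in the column group of $M$ has the same index and contains the columns indexed by $I'$.

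2) In case (a), a row is determined by its entries in a column basis, which has $L'/\log d$ elements, and $r\leq2^J$. In case (b), there are at most $2^{L'}$ distinct rows, and $\log d\leq J$.

3) Each column of $\phi(M[I'])$ is constant and contains a diagonal zero, so $\phi(M[I'])=0$. But $\phi(M)\neq0$, because $M$ is reduced.
\end{proof}

We can now prove the main theorem.

\begin{theorem}
\label{thm:main}
There is an absolute constant $C$ such that, for all $m,r\geq2$ and $n\geq1$, every $r$-restricted matching family of size $k\geq2$ in $\Z_m^n$ satisfies (\ref{eq:main1}) and (\ref{eq:main2}).
\end{theorem}

\begin{proof}
The dot products form a matching matrix $M$ with distinct rows, so $\log k\leq L(M)\leq n\log m$. Both proofs proceed in rounds and stop as soon as $|I|<2R$. Every completed round lowers the number of distinct entries, so there are at most $r$ rounds. The \emph{cost} of passing from $I$ to $I'$ is $\log(|I|/|I'|)$.

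\emph{Proof of (\ref{eq:main1}).} Let $\gamma=\log k/(2n\log m)\leq1/2$, and put
$$\Psi(I)=\log|I|-\gamma L(M[I]).$$
Initially $\Psi\geq\frac12\log k$. To begin a round, replace $I$ by a nonempty subset that maximizes $\Psi$, and replace $M$ by $M[I]$. If $|I|\geq2R$, make $M$ reduced and take $\phi$ from Lemma \ref{lem:maps} so that $\phi(M)$ is admissible. We claim that $L'=L(\phi(M))$ satisfies
\begin{equation}
\label{eq:small}
L'\leq\gamma^{-O(J)}\log d.
\end{equation}

Let $g=\gamma L'/4$. We may assume that $L'\geq2\log d$ and $g\geq C_2J^2$, since otherwise (\ref{eq:small}) is immediate. If the rows of $\phi(M)$ indexed by $I'$ are equal, then Lemma \ref{lem:restrict} gives $L(M[I'])\leq L(M)-L'/2$. By maximality, $|I'|\leq2^{-2g}|I|$.

So Theorem \ref{thm:compress} applies to $\phi(M)$ with $s=1$ and $t=\lfloor g/(C_2J^2)\rfloor$. Here $L'/g=4/\gamma$ and $L'/t=O(J^2/\gamma)$, so it gives a subset of cost at most $\lambda=\gamma^{-O(J)}$. By Lemma \ref{lem:restrict}, passing to this subset would lower $L(M)$ by at least $g/8-\log d$. Maximality yields $\gamma(g/8-\log d)\leq\lambda$, which proves (\ref{eq:small}).

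To end the round, pass to a largest set of equal rows of $\phi(M)$. By Lemma \ref{lem:restrict} and (\ref{eq:small}), this lowers the number of distinct entries and lowers $\Psi$ by at most $\gamma^{-O(J)}$. When we stop, $\Psi\leq J+1$. Hence
$$\tfrac12\log k\leq r\gamma^{-O(J)}+J+1.$$
As $\gamma\leq1/2$ and $J=O(\log r)$, this gives (\ref{eq:main1}).

\emph{Proof of (\ref{eq:main2}).} To begin a round, make $M$ reduced and fix $d$ and $\Phi$ from Lemma \ref{lem:maps}. Let $\ell=\lceil\log d\rceil$ and $L_0=64C_2J^2\ell^2$. For the current set $I$, choose $\phi\in\Phi$ such that $M'=\phi(M[I])$ is admissible, and let $L'=L(M')$.

If $L'<L_0$, pass to a largest set of equal rows of $M'$. This costs at most $L_0$ and, by Lemma \ref{lem:restrict}, completes the round.

Otherwise, put $g=L'/(4\ell)$ and $s=t=\lfloor\sqrt{g/(C_2J^2)}\rfloor$. We claim that, at cost at most $(2\ell)^{O(J)}\sqrt{L'}$, the rows or the columns of $M'$ can be confined to a coset of a subgroup of index at least $2^{g/8}$. This is the conclusion of Theorem \ref{thm:compress} if its hypothesis on sums of rows holds.

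If the hypothesis fails, some sum of $s$ independent rows has probability greater than $2^{-2g}$. Let ${\bf U}$ be the tuple of rows conditioned on having this sum. Its divergence from the unconditioned tuple is at most $2g\leq L'$. The sum over any subset of the coordinates of ${\bf U}$ is determined by the other coordinates, so its entropy is at most $\TC({\bf U})\leq2g$. Expanding coefficients in binary, we get $\h({\bf U})\leq2g\ell=L'/2$. Theorem \ref{thm:coset}, applied to the row group, gives a coset of index at least $2^{L'/8}$ at cost $O(L'/s)$. This proves the claim.

Pass to the corresponding subset of $I$ and repeat. By Lemma \ref{lem:restrict}, applied to $M'$ and the identity map, $L'$ falls by at least $g/8-\log d\geq L'/(64\ell)$. So the cost of the step is at most $(2\ell)^{O(J)}$ times the decrease in
$$\sum_{\phi\in\Phi}\sqrt{L(\phi(M[I]))}.$$
No term of this sum ever increases, and the sum starts at no more than $R\sqrt{n\log m}$. A round therefore costs at most $(2\log m)^{O(J)}\sqrt n$. Adding up the rounds and the final $J+1$ gives (\ref{eq:main2}).
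\end{proof}

\subsection{On the Length of Matching Vector Codes}

\begin{corollary}
\label{cor:codes}
Every $r$-query MV code with message length $k\geq2$, length $N$ and modulus $m$ satisfies
\begin{equation*}
\begin{split}
\log N&\geq\tfrac12(\log k)^{1+1/(C\log r)}\quad{\rm and}\\
\log N&\geq(\log k)^2/(2\log m)^{2C\log r}.
\end{split}
\end{equation*}
In particular, if $N\leq k^A$, then $r\geq(\log k)^{1/(C\log2A)}$. Conversely, for every $\epsilon\in(0,1]$ and infinitely many $k$, there is an MV code with $N\leq k^{4+2/\epsilon}$ and $r\leq4(\log k)^{1+2\epsilon}$.
\end{corollary}

\begin{proof}
The lower bounds follow from Theorem \ref{thm:main}, since $\log N=n\log m\geq n$.

The converse uses a known type of construction (see \cite{DGY11,YGK12}). Let $w\geq2$, $h=\lceil w^\epsilon\rceil$ and $m=wh^2$. For $x\in\{0,\ldots,h-1\}^w$, put
$${\bf u}_x=(\|x\|^2,1,-2x)\quad{\rm and}\quad{\bf v}_x=(1,\|x\|^2,x).$$
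Then $\langle{\bf u}_x,{\bf v}_y\rangle=\|x-y\|^2<m$. So these vectors form an $m$-restricted family of size $k=h^w$ in $\Z_m^{w+2}$. The stated bounds follow from $w\leq\log k$ and $\log m\leq(2+1/\epsilon)\log h$.
\end{proof}

\section{Concluding Remarks}
\label{sec:con}

We have determined the query complexity of polynomial-length MV codes up to a polynomial, with no assumption on the modulus. We have not determined the exponent. We expect that $(\log k)^{1-o(1)}$ queries are necessary, which would mean that MV codes gain essentially nothing over Reed--Muller codes at polynomial length. The main loss in our argument is the factor $(L/g)^{400J}$ in Lemma \ref{lem:weights}.

Our bounds are in terms of the number of distinct dot products. Over suitable fields, a sparse decoding polynomial lets the decoder make fewer than $|S|+1$ queries \cite{Yek08,Efr12}. Theorem \ref{thm:main} still bounds the length of such a code in terms of $|S|$, but not in terms of the sparsity.

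Finally, even for $m=6$, a large gap remains between (\ref{eq:main2}) and Grolmusz's quasipolynomial lower bound. The exponent $1/2$ comes from the requirement $st=O(g)$ in Theorem \ref{thm:compress}, and we do not see how to avoid it.

\end{document}
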